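# Marginal relevance of hyperuniform noise in the two-dimensional stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article studies the two-dimensional stochastic heat equation with multiplicative noise $\beta\sigma(u)\dot W$ when the spatial covariance of $\dot W$ integrates to zero. The known weak coupling limits degenerate in this case, and power counting predicts that weak noise has no lasting effect. We show that this prediction is false. The noise becomes relevant at times $\exp(\mathrm{const}\cdot\beta^{-4})$, where it acts like an independent white noise with coefficient $\sigma\sigma'$ in place of $\sigma$. We identify the limiting one-point law, with a rate of convergence, as well as the two-point law and the Gaussian fluctuations. For the linear equation we locate the phase transition exactly and deduce that the associated directed polymer has no weak disorder phase. For nonlinear equations, the critical points of $\sigma$ become barriers.

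## 1 Introduction

This article is concerned with the stochastic heat equation in its critical dimension two, driven by a noise whose covariance has total integral zero. We begin by recalling the case of a positive integral and then explain why the degenerate case behaves differently.

Let $\beta>0$ and $a\in\mathbb R$, and consider the Itô equation
$$\partial_tu=\tfrac12\Delta u+\beta\sigma(u)\dot W,\qquad u(0,\cdot)=a,\qquad x\in\mathbb R^2,\tag{1}$$
where $\dot W$ is Gaussian with covariance $\delta(t-s)R(x-y)$. If $\int R>0$, every dyadic time scale adds a variance of order $\beta^2$. The natural time variable is then $Q=(4\pi)^{-1}\beta^2(\int R)\log t$. For a Gaussian mollifier and $Q$ below a threshold, Dunlap and Gu [9] showed that the law of $u(t,x)$ converges as $\beta\to0$ to that of $\Xi_{a,Q}(Q)$, where
$$d\Xi_{b,Q}(q)=J(Q-q,\Xi_{b,Q}(q))\,dB(q),\quad \Xi_{b,Q}(0)=b,\quad J(Q,b)^2=\mathbb E\,\sigma(\Xi_{b,Q}(Q))^2.\tag{2}$$

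Now suppose that $\int R=0$. Such a noise is called *hyperuniform* [19]. Examples are spatial derivatives of mollified white noise and mollified noises with spectral density $|k|^\alpha$, $\alpha>0$. The variable $Q$ above vanishes identically. Moreover, the additive equation $\partial_tZ=\frac12\Delta Z+\dot W$ now has a stationary solution of finite variance, just as it does in dimension three. This suggests that $u$ should stay close to $a$ for all times when $\beta$ is small. To our knowledge it has remained open whether this is so, even for $\sigma(u)=u$.

A formal computation indicates the answer. Near a point where the local mean of $u$ is $b$, one expects $u\approx b+\beta\sigma(b)Z$, and hence
$$\beta\sigma(u)\dot W\approx\beta\sigma(b)\dot W+\beta^2\sigma(b)\sigma'(b)\,Z\dot W.\tag{3}$$
The first term has no low frequencies. The second does, because the spectral density of $Z\dot W$ at the origin is
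$$\kappa=\frac1{(2\pi)^2}\int_{\mathbb R^2}\frac{\hat R(k)^2}{|k|^2}\,dk>0.\tag{4}$$
Theorem 1 below shows that the second term governs the long-time behaviour. The limit is again given by (2), but with
$$\sigma\ \text{ replaced by }\ \sigma\sigma',\qquad Q=\frac{\kappa\beta^4}{4\pi}\log t.$$
The power $\beta^4$ does not depend on how fast $\hat R$ vanishes at the origin. In macroscopic variables, where the noise has correlation length $\varepsilon$, the nontrivial coupling is $\beta=\hat\beta(\log\varepsilon^{-1})^{-1/4}$ rather than $\hat\beta(\log\varepsilon^{-1})^{-1/2}$. For $\sigma(u)=u$ the transition occurs at $\hat\beta^4=2\pi/\kappa$.

We next discuss related work. For the linear equation with $\int R>0$, the log-normal limit, the phase transition and the Gaussian fluctuations are due to Caravenna, Sun and Zygouras [3]. The nonlinear theory of [9] was extended by Dunlap and Graham [7] to systems and to a larger range of couplings. Gaussian fluctuations were obtained by Tao [18] and in [8], and Castillo and Dunlap [4] treat critical long-range correlations. In all of these works the first term of (3) drives the limit. The polymer results of Lacoin [14] concern nonnegative covariances.

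The generation of white noise by a nonlinearity is familiar from the renormalization group analysis of Medina, Hwa, Kardar and Zhang [15]. It has been established for the one-dimensional KPZ equation with rough noise by Hairer [11] and by Gerencsér and Toninelli [10]. Caravenna and Cottini [2] obtain a new white noise from a singular product in the linear two-dimensional model. For random walks in space-time random media, which form a linear model, Drillick and Parekh [6] find that degeneracies of the environment change the critical scale. The second moment of the linear version of (1) is governed by the operator $-\Delta-\beta^2R$, and Simon [17] showed that this operator has an exponentially weak bound state even when $\int R=0$.

Our proof draws on two further sources. The expansion (3), carried out in the mild formulation under the assumption that $\sigma\sigma'$ is Lipschitz, is the one used by Jentzen and Röckner [12] for their Milstein scheme. We need it over exponentially long times, where its correction term dominates. The passage from the resulting effective equation to (2) follows the plan of [9]. We give that step in full, since our effective noise is not Gaussian.

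Section 2 states the assumptions and Section 3 the main result. Section 4 applies it to directed polymers and to a uniformly elliptic coefficient. Section 5 contains the proof.

We close the introduction with some limitations. We treat scalar equations with constant initial data. Our range of $Q$ is optimal for the linear equation, but we do not claim this for every $\sigma$, and our rate of convergence is not optimized. It would be interesting to know whether the linear equation converges to the critical stochastic heat flow in a window around the transition, and whether the barriers of Section 4.2 survive for large $Q$.

## 2 Setting and assumptions

Let $\xi$ be a space-time white noise on $[0,\infty)\times\mathbb R^2$, with completed filtration $(\mathcal F_t)$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $\|\cdot\|=\|\cdot\|_2$, and $\mathcal W_2$ for the quadratic Wasserstein distance. Let $G_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$, and let $P_t$ denote convolution with $G_t$.

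**Assumption 1 (Noise).** The real function $\varphi\in L^1\cap L^2(\mathbb R^2)$ is nonzero and satisfies
$$\int\varphi=0,\qquad \int|\varphi(z)|\,|z|^\theta\,dz<\infty\quad\text{for some }\theta\in(0,1].$$
The noise is the spatial convolution $\dot W=\varphi*\xi$.

Thus $R(x)=\int\varphi(x+z)\varphi(z)\,dz$ and $\hat R(k)=|\hat\varphi(k)|^2\le C|k|^{2\theta}$. In particular, the constant $\kappa$ in (4) is finite and positive. We put
$$\lambda=\frac{\kappa\beta^4}{4\pi}.$$

**Assumption 2 (Diffusion coefficient).** The function $\sigma\in C^1(\mathbb R)$ has a bounded derivative, and $g:=\sigma\sigma'$ is Lipschitz with constant $L$.

**Assumption 3 (Time horizon).** The number $Q_*>0$ satisfies $L^2Q_*<1$. We put $T=e^{Q_*/\lambda}$.

Define $(\Phi h)(y)=\int\varphi(z)h(y+z)\,dz$, so that $\int h\dot W=\int(\Phi h)\,\xi$. For a deterministic function $h$ and a random field $F$, Young's and Minkowski's inequalities give
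$$\Big(\int\|\Phi(hF)(y)\|^2dy\Big)^{1/2}\le\min\Big\{\|\varphi\|_{L^1}\|h\|_{L^2}\sup_y\|F(y)\|,\ \ \|\varphi\|_{L^2}\int|h(y)|\,\|F(y)\|\,dy\Big\}.\tag{5}$$

**Proposition 1 (Existence and uniqueness).** *There is a unique predictable field $u$, bounded in $L^2(\Omega)$ on bounded time intervals, such that*
$$u(t,x)=a+\beta\int_0^t\!\!\int\Phi\big(G_{t-r}(x-\cdot)\,\sigma(u(r,\cdot))\big)(y)\,\xi(dr,dy).\tag{6}$$
*The law of $u(t,x)$ does not depend on $x$.*

This follows by Picard iteration from Itô's isometry and the second bound in (5).

## 3 Limit equation and main result

Let $B$ be a standard Brownian motion. For $Q\in[0,Q_*]$ and $b\in\mathbb R$ consider
$$d\Xi_{b,Q}(q)=J(Q-q,\Xi_{b,Q}(q))\,dB(q),\quad\Xi_{b,Q}(0)=b,\quad J(Q,b)=\|g(\Xi_{b,Q}(Q))\|.\tag{7}$$
Write $\mu_{Q,b}$ for the law of $\Xi_{b,Q}(Q)$. The next proposition is essentially contained in [9, 7]. A short proof is given in Section 5.6.

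**Proposition 2 (Limit equation).** *There is exactly one continuous function $J:[0,Q_*]\times\mathbb R\to[0,\infty)$, Lipschitz in $b$ uniformly in $q$, for which (7) holds. Moreover,*
$$|J(q,b)-J(q',b')|+\mathcal W_2(\mu_{q,b},\mu_{q',b'})\le C|b-b'|+C(1+|b|)\,|q-q'|^{1/2}.\tag{8}$$

**Theorem 1 (Main result).** *Let Assumptions 1–3 hold, and write $t=e^{Q/\lambda}$.*

*(i) There are $c,C,\beta_0>0$, depending only on $\varphi,\sigma,Q_*$, such that*
$$\mathcal W_2\big(\operatorname{Law}u(t,x),\,\mu_{Q,a}\big)\le C(1+|a|)\,\beta^c$$
*for all $\beta\le\beta_0$, $Q\in[0,Q_*]$, $a\in\mathbb R$ and $x\in\mathbb R^2$.*

*(ii) Let $0<q<Q\le Q_*$ and $|x_\beta|^2=e^{q/\lambda}$. As $\beta\to0$, the law of $(u(t,0),u(t,x_\beta))$ converges weakly to $\mathbb E[\mu_{q,\zeta}\otimes\mu_{q,\zeta}]$, where $\zeta=\Xi_{a,Q}(Q-q)$.*

*(iii) Let $0<Q\le Q_*$, $\psi\in C_c^\infty(\mathbb R^2)$ and $\chi\in C_c^\infty([0,1]\times\mathbb R^2)$. As $\beta\to0$, the variables*
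$$X_\beta=\beta^{-2}\int\psi(x)\big(u(t,\sqrt t\,x)-a\big)\,dx,\qquad X'_\beta=\frac1t\int_0^t\!\!\int\chi\Big(\frac rt,\frac y{\sqrt t}\Big)\,\xi(dr,dy)$$
*converge jointly in law to independent centred Gaussian variables. Their variances are $\kappa J(Q,a)^2\int_0^1\|P_s\psi\|_{L^2}^2\,ds$ and $\|\chi\|_{L^2}^2$.*

Part (i) says that the one-point law depends on the noise only through $\kappa$, and on $\sigma$ only through $|\sigma\sigma'|$. Part (ii) says that two points share their history at scales above their distance and evolve independently below it. The first variance in (iii) is that of the heat equation with additive space-time *white* noise. So the solution is not hyperuniform when $J(Q,a)>0$, and its fluctuations are asymptotically independent of the large-scale part of $\xi$.

## 4 Examples

Assumption 1 holds for $\varphi=\partial_1G_{1/2}$, in which case $\kappa=3/(32\pi)$. It holds for $\hat\varphi(k)=|k|^{\alpha/2}e^{-|k|^2}$ with any $\alpha>0$. It also holds for every nonzero real Schwartz function $\varphi$ whose Fourier transform vanishes near the origin.

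### 4.1 The linear equation and directed polymers

Let $\sigma(b)=b$ and $a=1$, so that $g(b)=b$ and $L=1$. Then (7) is solved by $J(q,b)=|b|(1-q)^{-1/2}$. Comparing Wiener chaos expansions and reversing time shows that $u(t,0)$ has the law of the polymer partition function (cf. [1])
$$\mathcal Z_t^\beta=\mathbf E_X\exp\Big(\beta\int_0^t\!\!\int\varphi(X_r-y)\,\xi(dr,dy)-\tfrac12\beta^2R(0)\,t\Big),$$
where $X$ is an independent planar Brownian motion started at $0$. This is a positive martingale in $t$, with an almost sure limit $\mathcal Z^\beta_\infty$.

**Corollary 1 (Phase transition and absence of weak disorder).** *Let $t=e^{Q/\lambda}$, and let $\mathcal N$ be a standard normal variable.*

*(a) If $0\le Q<1$, then $\mathcal Z_t^\beta$ converges in law to $e^{\varsigma\mathcal N-\varsigma^2/2}$ as $\beta\to0$, where $\varsigma^2=\log\frac1{1-Q}$.*

*(b) If $Q\ge1$, then $\mathcal Z_t^\beta\to0$ in probability as $\beta\to0$.*

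*(c) For every $\beta>0$, we have $\mathcal Z_\infty^\beta=0$ almost surely.*

*Proof.* Part (a) is Theorem 1(i), which also gives $\mathbb E(\mathcal Z_t^\beta)^{1/2}\to(1-Q)^{1/8}$. This expectation is nonincreasing in $t$. Letting $Q\uparrow1$ therefore proves (b), and shows that $\mathbb E(\mathcal Z_\infty^\beta)^{1/2}\to0$ as $\beta\to0$.

For (c) we use a Gaussian form of the monotonicity in $\beta$ from [5]. For $\eta\in(0,1)$ let
$$T_\eta f(\xi)=\mathbb E\big[f(\eta\xi+\sqrt{1-\eta^2}\,\xi')\mid\xi\big],$$
where $\xi'$ is an independent copy of $\xi$. Then $T_\eta\mathcal Z_t^\beta=\mathcal Z_t^{\eta\beta}$, so Fatou's lemma gives $T_\eta\mathcal Z_\infty^\beta\le\mathcal Z_\infty^{\eta\beta}$. For every $f\in L^1$ we have $T_\eta f\to\mathbb Ef$ in $L^1$ as $\eta\to0$. Indeed, this holds on $L^2$ by the chaos expansion, and $T_\eta$ is a contraction of $L^1$. Hence
$$(\mathbb E\mathcal Z_\infty^\beta)^{1/2}\le\liminf_{\eta\to0}\mathbb E(\mathcal Z_\infty^{\eta\beta})^{1/2}=0.\qquad\square$$

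### 4.2 A uniformly elliptic equation with barriers

Suppose that $g(b_0)=0$. By (7), the Lipschitz property of $J$ and Gronwall's lemma,
$$J(Q,b_0)^2\le L^2\|\Xi_{b_0,Q}(Q)-b_0\|^2\le C\int_0^QJ(q,b_0)^2\,dq.$$
So $J(\cdot,b_0)=0$, and by pathwise uniqueness no solution of (7) crosses $b_0$. This applies to the critical points of $\sigma$ as well as to its zeros.

For instance, let $\sigma(b)=2+\sin b$, for which $L=3$, and let $|a|<\pi/2$. For $0<Q<1/9$, the law $\mu_{Q,a}$ is not a point mass, because $J(0,a)>0$. Nevertheless, Theorem 1 gives
$$\big\|\operatorname{dist}\big(u(e^{Q/\lambda},x),[-\tfrac\pi2,\tfrac\pi2]\big)\big\|\le C\beta^c.$$
In (2), by contrast, the same $\sigma$ gives $J\ge1$, and there is no barrier.

## 5 Proof of Theorem 1

In this section $\beta$ is small, all times lie in $[0,T]$, and $C$ denotes constants depending only on $\varphi,\sigma,Q_*$. A time integral is zero if its upper limit is below its lower limit. Fix $p\in(2,3)$ with $(p-1)L\sqrt{Q_*}<1$, and put
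$$A=1+|a|,\qquad\ell=\beta^{-1/2},\qquad\varrho=\ell^{3/\theta},\qquad c=\min\Big\{\frac\theta4,\frac{p-2}{4p}\Big\}.$$
Further, let
$$\bar u(t,x)=\mathbb E[u(t,x)\mid\mathcal F_{(t-\ell)_+}],\qquad N=1+\sup_{t\le T,\,x}\|u(t,x)\|<\infty.$$

For $r\ge\ell$ and $K_\tau=R*G_\tau$ define
$$Y(r,y)=c_\beta\int_{r-\ell}^r\int_{|y-y'|\le\varrho}K_{r-r'}(y-y')\,\xi(dr',dy'),$$
where $c_\beta>0$ is chosen so that $\mathbb EY^2=\kappa$. The field $Y(r,\cdot)$ is Gaussian and independent of $\mathcal F_{r-\ell}$. The *effective equation* is
$$v(t,x)=a+\beta^2\int_\ell^{t-\ell}\!\!\int G_{t-r}(x-y)\,g(v(r,y))\,Y(r,y)\,\xi(dr,dy).\tag{9}$$
It defines $v$ recursively on time intervals of length $\ell$, and $v(t,\cdot)$ is $\mathcal F_{(t-\ell)_+}$-measurable. We put $M_r(t,x)=\mathbb E[v(t,x)\mid\mathcal F_r]$.

Since $G_\tau^2=G_{\tau/2}/(4\pi\tau)$, we have the following isometry. If $F(r,\cdot)$ is $\mathcal F_{r-\ell}$-measurable and $I\subset[\ell,t-\ell]$, then
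$$\Big\|\beta^2\int_I\!\int G_{t-r}(x-y)\,F\,Y\,\xi(dr,dy)\Big\|^2=\lambda\int_IP_{(t-r)/2}\big[\|F(r,\cdot)\|^2\big](x)\,\frac{dr}{t-r}.\tag{10}$$
Here $\lambda\int_Idr/(t-r)\le Q_*$.

We also need a localized version of (9). Let $t_1=t_0+S$ with $S\ge\ell$, let $y\in\mathbb R^2$, and let $b\in L^2(\Omega)$ be $\mathcal F_{t_0}$-measurable. For $t\in[t_0,t_1]$ define
$$w(t,x)=b+\beta^2\int_{t_0+\ell}^{t-\ell}\int_{|y'-y|\le\sqrt S}G_{t-r}(x-y')\,g(w(r,y'))\,Y(r,y')\,\xi(dr,dy'),$$
and write $w_y=w(t_1,y)$. This variable is a function of $b$ and of the noise in $[t_0,t_1]\times\{|y'-y|\le\sqrt S+\varrho\}$. Its conditional law given $\mathcal F_{t_0}$ depends only on $S$ and $b$, and is denoted by $\nu_{S,b}$.

Finally, let $v^b$ be the solution of (9) with initial value $b\in\mathbb R$, and put
$$\mathcal E(Q)=\sup_{0\le q\le Q,\ b\in\mathbb R}\frac{\mathcal W_2(\operatorname{Law}v^b(e^{q/\lambda},0),\,\mu_{q,b})}{1+|b|}.$$

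The proof rests on five groups of estimates, established in Sections 5.1–5.5. The first consists of the moment bounds
$$\|v(t,x)\|_p\le CA,\qquad\Big(\int|z|^p\,\nu_{S,b}(dz)\Big)^{1/p}\le C(1+|b|).\tag{11}$$
In particular, $\mathcal E\le C$. The second is a rigorous form of (3): for $r\ge\ell$,
$$\big\|\Phi\big(\sigma(u(r,\cdot))\big)(y)-\beta\,g(\bar u(r,y))\,Y(r,y)\big\|\le C\beta^{1+\theta/4}N.\tag{12}$$
The third reduces (1) to (9):
$$\|u(t,x)-v(t,x)\|+\|\bar u(t,x)-v(t,x)\|\le CA\beta^{\theta/4},\qquad N\le CA.\tag{13}$$
The fourth allows us to restart from constant data. For $t_0<t\le t_1=t_0+S$ and $S\ge\ell$,
$$\|M_{t_0}(t,x)-M_{t_0}(t_1,y)\|^2\le C\lambda A^2\Big[\Big(\frac S{t-t_0}\Big)^{1/2}+\frac{|x-y|^2}S\Big],\tag{14}$$
$$\|v(t_1,y)-w_y\|\le C\|b-M_{t_0}(t_1,y)\|+C\sqrt\lambda\,A.\tag{15}$$
Taking $t_0=0$ and initial value $b$ in (15) gives
$$\mathcal W_2(\nu_{S,b},\mu_{\lambda\log S,\,b})\le\big(C\sqrt\lambda+\mathcal E(\lambda\log S)\big)(1+|b|).\tag{16}$$

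The fifth is an averaging estimate. Let $s=\beta\tau$, and suppose that $\varrho^2\le s\le r\le t\le r+\tau$. Let $\omega$ be a probability density on $\mathbb R^2$ with $\int|y|^2\omega\le D\tau$ and $\omega\le D/\tau$. Define $\Gamma_r\ge0$ by
$$\Gamma_r^2=\kappa^{-1}\int\omega(y)\,g(v(r,y))^2\,Y(r,y)^2\,dy.$$
Then, with a constant that also depends on $D$,
$$\big\|\Gamma_r-J\big(\lambda\log s,\,M_{r-s}(t,0)\big)\big\|\le CA\big(\beta^c+\mathcal E(\lambda\log s)\big).\tag{17}$$

**Proof of (i).** For $q\in[0,Q]$ put $\tau=e^{(Q-q)/\lambda}$, $r=t-\tau$ and $\hat M_q=M_r(t,0)$. This is a continuous martingale with $\hat M_0=a$ and $\hat M_Q=v(t,0)$. By (9), its quadratic variation has density $\hat\Gamma_q^2$, where $\hat\Gamma_q=\Gamma_r1_{[\ell,t-\ell]}(r)$ and $\omega=G_{\tau/2}$. On an extension of the probability space there is therefore a Brownian motion $B$ with
$$\hat M_q=a+\int_0^q\hat\Gamma_{q'}\,dB(q')$$
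(see [13, Theorem 3.4.2]). Let $\Xi=\Xi_{a,Q}$ be driven by this $B$.

The condition $\varrho^2\le\beta\tau\le r$ holds outside a set of $q$ of measure at most
$$\lambda\log(\varrho^2/\beta)+\lambda\log(1+\beta)\le C\beta^3.$$
On that exceptional set we use $\|\hat\Gamma_q\|+\|J(Q-q,\hat M_q)\|\le CA$. Elsewhere (17) applies, and by (10) and (11),
$$\lambda\log s=Q-q-\lambda\log(1/\beta),\qquad\|M_{r-s}(t,0)-\hat M_q\|^2\le C\lambda A^2.$$
Together with (8), this gives
$$\int_0^Q\|\hat\Gamma_q-J(Q-q,\hat M_q)\|^2\,dq\le CA^2\Big(\beta^{2c}+\int_0^Q\mathcal E(q)^2\,dq\Big).$$
Since $J$ is Lipschitz in its second argument, Itô's isometry and Gronwall's lemma yield
$$\sup_{q\le Q}\|\hat M_q-\Xi(q)\|^2\le CA^2\Big(\beta^{2c}+\int_0^Q\mathcal E(q)^2\,dq\Big).\tag{18}$$
This holds for all $a$ and $Q$, so $\mathcal E(Q)^2\le C\beta^{2c}+C\int_0^Q\mathcal E^2$. A second application of Gronwall's lemma gives $\mathcal E\le C\beta^c$. With (13), this proves (i).

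**Proof of (ii).** Take $S=\beta|x_\beta|^2$, $t_1=t$, $t_0=t-S$ and $b=M_{t_0}(t,0)$. By (13)–(15), the pair $(u(t,0),u(t,x_\beta))$ differs from $(w_0,w_{x_\beta})$ by $o(1)$ in $L^2$. For small $\beta$ we have $|x_\beta|>2(\sqrt S+\varrho)$. So $w_0$ and $w_{x_\beta}$ are conditionally independent given $\mathcal F_{t_0}$, each with law $\nu_{S,b}$. Now $\lambda\log S\to q$, and $b=\hat M_{Q-\lambda\log S}$ converges to $\zeta$ in $\mathcal W_2$ by (18). The claim follows from (16) and (8).

**Proof of (iii).** We may assume $\psi\ne0$, and we allow constants to depend on $\psi$ and $\chi$. Put $h_r=P_{t-r}[t^{-1}\psi(\cdot/\sqrt t)]$. By (6),
$$X_\beta=\beta^{-1}\int_0^t\!\!\int\Phi\big(h_r\,\sigma(u(r,\cdot))\big)\,\xi(dr,dy).$$
Minkowski's inequality gives the commutator bound
$$\Big(\int\|\Phi(hF)(y)-h(y)(\Phi F)(y)\|^2dy\Big)^{1/2}\le\sup_y\|F(y)\|\int|\varphi(z)|\,\|h(\cdot+z)-h\|_{L^2}\,dz.\tag{19}$$
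For $h=h_r$ and $F=\sigma(u(r,\cdot))$, the right side is at most $CAt^{-(1+\theta)/2}$. The commutator therefore contributes at most $CA\beta^{-1}t^{-\theta/2}$ to $\|X_\beta\|$. The times $r\le\ell$ contribute at most $CA\beta^{-1}(\ell/t)^{1/2}$. Both quantities tend to zero, so (12) and (13) give, in $L^2$,
$$X_\beta=\int_\ell^t\!\!\int h_r\,g(v)\,Y\,\xi(dr,dy)+o(1).$$

This martingale has quadratic variation $\kappa\int_\ell^t\|h_r\|_{L^2}^2\Gamma_r^2\,dr$, where $\omega=h_r^2/\|h_r\|_{L^2}^2$. These densities satisfy the hypotheses of (17) with $\tau=t$ and a fixed $D$. For $r\in[\beta t,t]$ and $s=\beta t$, (10) gives $\|M_{r-s}(t,0)-a\|^2\le CA^2\lambda\log(1/\beta)$. Hence $\Gamma_r\to J(Q,a)$ in $L^2$, uniformly in such $r$. Smaller $r$ contribute $O(\beta)$ to the expected quadratic variation. Since $\|h_r\|_{L^2}^2=t^{-1}\|P_{1-r/t}\psi\|^2_{L^2}$, the quadratic variation converges in $L^1$ to the stated variance.

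The covariation with $X'_\beta$ has the form $\int_\ell^tI_r\,dr$, where $I_r$ is $\mathcal F_r$-measurable, $\|I_r\|\le CA/t$ and $\mathbb E[I_r\mid\mathcal F_{r-\ell}]=0$. Its second moment is therefore at most $CA^2\ell/t$, which tends to zero. The central limit theorem for continuous martingales completes the proof. $\square$

### 5.1 Moment bounds: Proof of (11)

For predictable $h$ we have Zakai's inequality [20],
$$\Big\|\iint h\,\xi(dr,dy)\Big\|_p^2\le(p-1)\iint\|h\|_p^2\,dr\,dy.$$
It follows from Itô's formula for the $p$-th power and Hölder's inequality. In particular, $\|Y\|_p^2\le(p-1)\kappa$. As $v(r,y)$ and $Y(r,y)$ are independent, (9) gives
$$\|v(t,x)-a\|_p\le(p-1)\sqrt{Q_*}\,\big(|g(0)|+L\sup\|v\|_p\big).$$
The supremum is finite by the recursive construction, so it can be absorbed by our choice of $p$. The same argument applies to $w$ with deterministic $b$.

### 5.2 Expansion of the diffusion coefficient: Proof of (12)

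Plancherel's identity shows that, for $\tau>0$, $h\ge0$ and $z\in\mathbb R^2$,
$$\|G_{\tau+h}(\cdot+z)-G_\tau\|_{L^2}^2\le\frac C\tau\min\Big\{1,\frac{h+|z|^2}\tau\Big\}\le C\,\frac{(h+|z|^2)^\theta}{\tau^{1+\theta}}.\tag{20}$$
The field $\bar u(t,x)$ is given by (6) with upper limit $(t-\ell)_+$. The second bound in (5) therefore gives
$$\|u(t,x)-\bar u(t,x)\|\le C\beta N\sqrt\ell.\tag{21}$$
Let $r'\in[r-\ell,r]$. We use the second bound in (5) for integration times above $r'-\ell$, and the first bound together with (20) for the others. This yields
$$\|\bar u(r,y)-\bar u(r',y')\|\le C\beta N\Big(\sqrt{r-r'}+\ell^{-\theta/2}\big(r-r'+|y-y'|^2\big)^{\theta/2}\Big).\tag{22}$$

Fix $r\ge\ell$ and $y$. Write $b=\bar u(r,y)$ and
$$Z(x)=\int_{r-\ell}^r\!\int\Phi\big(G_{r-r'}(x-\cdot)\big)(y')\,\xi(dr',dy').$$
This Gaussian field is independent of $b$ and has variance at most $C\ell$. We have
$$u(r,x)-\bar u(r,x)-\beta\sigma(b)Z(x)=\beta\int_{r-\ell}^r\!\int\Phi\Big(G_{r-r'}(x-\cdot)\big[\sigma(u(r',\cdot))-\sigma(b)\big]\Big)\,\xi(dr',dy').$$
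By (21) and (22), $\|u(r',y')-b\|\le C\beta N(\sqrt\ell+|y'-y|^\theta)$. So by (5), the right side has norm at most $C\beta^2\ell N(1+|x-y|^\theta)$. Using (22) once more, now with $r'=r$, we obtain
$$\|u(r,y+z)-b-\beta\sigma(b)Z(y+z)\|\le C\beta^{1+\theta/4}N(1+|z|^\theta).\tag{23}$$

Next, for all real $b$ and $\eta$,
$$|\sigma(b+\eta\sigma(b))-\sigma(b)-\eta g(b)|\le C\eta^2|\sigma(b)|.\tag{24}$$
Indeed, put $b_\eta=b+\eta\sigma(b)$. The $\eta$-derivative of the expression on the left equals
$$g(b_\eta)-g(b)+\sigma'(b_\eta)\big(\sigma(b)-\sigma(b_\eta)\big),$$
which is bounded by $C|\eta\sigma(b)|$.

Apply (24) with $\eta=\beta Z(y+z)$. By independence, the remainder has norm at most $C\beta^2\ell N$. With (23), this gives
$$\|\sigma(u(r,y+z))-\sigma(b)-\beta g(b)Z(y+z)\|\le C\beta^{1+\theta/4}N(1+|z|^\theta).$$
Now integrate against $\varphi(z)\,dz$. The term $\sigma(b)$ disappears because $\int\varphi=0$, and we obtain (12) with $(\Phi Z)(y)$ in place of $Y(r,y)$.

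It remains to compare these two variables. The kernel of $(\Phi Z)(y)$ is $K_{r-r'}(y-y')$, so
$$\|(\Phi Z)(y)\|^2=\frac1{(2\pi)^2}\int\hat R(k)^2\,\frac{1-e^{-\ell|k|^2}}{|k|^2}\,dk=\kappa+O(\ell^{-2\theta}).$$
The part of the kernel omitted from $Y$ satisfies
$$\int_0^\ell\!\!\int_{|x|>\varrho}K_\tau^2\,dx\,d\tau\le\|R\|_{L^\infty}\,\varrho^{-\theta}\int_0^\ell\!\!\int|x|^\theta|K_\tau|\,dx\,d\tau\le C\ell^{-1}.$$
Hence $c_\beta=1+O(\beta^{\theta/4})$ and $\|(\Phi Z)(y)-Y(r,y)\|\le C\beta^{\theta/4}$. This difference is independent of $g(b)$, and $\|g(b)\|\le CN$. This proves (12).

### 5.3 Reduction to the effective equation: Proof of (13)

We modify the formula for $\bar u(t,x)$ in three steps.

1. We remove the times $r\le\ell$. By (5), this costs at most $C\beta N\sqrt\ell$ in $L^2$.
2. We replace $\Phi(G_{t-r}(x-\cdot)\sigma(u))$ by $G_{t-r}(x-\cdot)\,\Phi(\sigma(u))$. By (19) and (20), this costs at most $C\beta N(\int_\ell^\infty\tau^{-1-\theta}d\tau)^{1/2}\le C\beta N$.
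3. We insert (12). This costs at most $C\beta^{2+\theta/4}N\sqrt{\log T}\le C\beta^{\theta/4}N$.

Thus $\bar u$ satisfies (9) up to an error of norm at most $C\beta^{\theta/4}N$. Applying (10) to $F=g(\bar u)-g(v)$ gives
$$\sup\|\bar u-v\|\le C\beta^{\theta/4}N+L\sqrt{Q_*}\,\sup\|\bar u-v\|.$$
The last term can be absorbed. With (21) and (11), we get $N\le CA+C\beta^{\theta/4}N$. So $N\le CA$ for small $\beta$, and (13) follows.

### 5.4 Restarting from constant data: Proof of (14) and (15)

For (14), split the stochastic integrals at time $t_0-S$. On $[t_0-S,t_0]$ we estimate the two integrals separately by (10), which gives $C\lambda A^2\log(1+S/(t-t_0))$. For earlier times $r$ we have $t-r\ge S\ge\ell$, so both integrands are present. By (20), their difference contributes at most
$$C\lambda A^2\int_S^\infty\frac{S+|x-y|^2}{\tau^2}\,d\tau.$$
Since $\log(1+z)\le\sqrt z$ and $S\ge t-t_0$, this proves (14).

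For (15), put $\delta=\|b-M_{t_0}(t_1,y)\|$ and
$$d(t,x)=\|v(t,x)-w(t,x)\|^2,\qquad f_1=\Big(\frac S{t-t_0}\Big)^{1/2},\qquad f_2=\frac{|x-y|^2}S.$$
The difference $v-w$ is the orthogonal sum of $M_{t_0+\ell}(t,x)-b$ and a stochastic integral over $[t_0+\ell,t-\ell]$. By (10) and (14), the first summand has squared norm at most $C\delta^2+C\lambda A^2(f_1+f_2)$.

In the stochastic integral, the region $|y'-y|>\sqrt S$ involves only $g(v)$. Its indicator is at most $f_2(y')$, and $P_{\tau/2}f_2=f_2+\tau/S$. So this region contributes at most $CA^2(f_2+\lambda)$. On the remaining region we use the Lipschitz bound for $g$. Since $f_1\ge1$, we obtain
$$d\le C_0(\delta^2+\lambda A^2)f_1+C_0A^2f_2+\mathcal Kd,$$
where
$$\mathcal Kf(t,x)=L^2\lambda\int_{t_0}^{t-\ell}P_{(t-r)/2}f(r,\cdot)(x)\,\frac{dr}{t-r}.$$

Let $\vartheta=L^2Q_*<1$. Because $\int_0^1((1-z)^{-1/2}-1)\,z^{-1}dz<2$, we have
$$\mathcal Kf_1\le(\vartheta+2L^2\lambda)f_1,\qquad\mathcal Kf_2\le\vartheta f_2+L^2\lambda f_1.$$
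Put $C_2=C_0/(1-\vartheta)$ and $C_1=2(C_0+L^2C_2)/(1-\vartheta)$. For small $\beta$, the function
$$f=C_1(\delta^2+\lambda A^2)f_1+C_2A^2f_2$$
then satisfies $d-f\le\mathcal K(d-f)$. Induction over time intervals of length $\ell$ gives $d\le f$. At the point $(t_1,y)$ we have $f_1=1$ and $f_2=0$, which proves (15).

### 5.5 Averaging of the quadratic variation: Proof of (17)

Take $t_0=r-s$ and $b=M_{t_0}(t,0)$. For each $y$, let $w_y$ be the localized solution with $t_1=r$ and this same $b$. Applying (14) on the interval $[t_0,t]$, whose length lies between $s$ and $2\tau$, gives
$$\|M_{t_0}(r,y)-b\|^2\le C\lambda A^2\big(\beta^{-1/2}+|y|^2/s\big).$$
Put
$$U_y=\kappa^{-1}g(w_y)^2\,Y(r,y)^2,\qquad\tilde\Gamma=\Big(\int\omega(y)\,U_y\,dy\Big)^{1/2}.$$
Both $v(r,y)$ and $w_y$ are $\mathcal F_{r-\ell}$-measurable. The triangle inequality in $L^2(\omega)$ and (15) therefore give
$$\|\Gamma_r-\tilde\Gamma\|^2\le L^2\int\omega(y)\,\|v(r,y)-w_y\|^2\,dy\le CA^2\lambda/\beta.\tag{25}$$

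Now condition on $\mathcal F_{t_0}$. The variables $U_y$ have the common mean $m=\int g^2\,d\nu_{s,b}$. By (11), their moments of order $p/2$ are at most $C(1+|b|)^p$. Since $\varrho\le\sqrt s$, the variables $U_y$ and $U_{y'}$ are independent when $|y-y'|>4\sqrt s$. The remaining pairs have $\omega\otimes\omega$-measure at most $Cs/\tau=C\beta$.

Truncate $U_y$ at the level $H=\beta^{-1/p}(1+|b|)^2$. The discarded part has mean at most $C(1+|b|)^pH^{1-p/2}$. The $\omega$-average of the truncated variables has standard deviation at most $CH\sqrt\beta$. Consequently,
$$\mathbb E\big[|\tilde\Gamma-\sqrt m|^2\mid\mathcal F_{t_0}\big]\le\mathbb E\big[|\tilde\Gamma^2-m|\mid\mathcal F_{t_0}\big]\le C(1+|b|)^2\beta^{1/2-1/p}.\tag{26}$$
Finally, $|\sqrt m-J(\lambda\log s,b)|\le L\,\mathcal W_2(\nu_{s,b},\mu_{\lambda\log s,\,b})$ and $\|b\|\le CA$. Combining this with (16), (25) and (26) proves (17).

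### 5.6 The limit equation: Proof of Proposition 2

Let $\Lambda(q)=L(1-L^2q)^{-1/2}$. Consider continuous functions $J\ge0$ for which $J(q,\cdot)$ has Lipschitz constant at most $\Lambda(q)$. Let $\Xi^J$ solve the stochastic equation in (7), and put $\mathcal TJ(Q,b)=\|g(\Xi^J_{b,Q}(Q))\|$. Gronwall's lemma gives
$$\|\Xi^J_{b,Q}(Q)-\Xi^J_{b',Q}(Q)\|^2\le|b-b'|^2\exp\int_0^Q\Lambda^2=\frac{|b-b'|^2}{1-L^2Q},$$
$$\mathcal TJ(Q,0)^2\le2g(0)^2+C_3\int_0^QJ(q,0)^2\,dq.$$
So $\mathcal T$ preserves the Lipschitz bound and the bound $J(q,0)^2\le2g(0)^2e^{C_3q}$.

For $Q'<Q$, the process $\Xi^J_{b,Q}$ evolves after time $Q-Q'$ like $\Xi^J_{b',Q'}$. Its starting point $b'$ satisfies $\|b'-b\|\le C(1+|b|)\sqrt{Q-Q'}$. This gives (8) for $\mathcal TJ$ and for the terminal laws. In particular, $\mathcal TJ$ is continuous.

For two functions $J,J'$ obeying these bounds, put $n(q)=\sup_b|J(q,b)-J'(q,b)|/(1+|b|)$. Gronwall's lemma shows that
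$$|\mathcal TJ(Q,b)-\mathcal TJ'(Q,b)|^2\le C(1+|b|)^2\int_0^Qn(q)^2\,dq.$$
Some iterate of $\mathcal T$ is therefore a contraction for the complete metric $\sup_qn(q)$, which gives existence. The last inequality holds, with another constant, for any two uniformly Lipschitz solutions. This gives uniqueness. $\square$
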